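\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\At}{\widetilde{A}}
\newcommand{\BE}{\mathbb{E}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\TV}{\mathrm{TV}}

\title{On finite complexes of type $\At_d$: mixing and counting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Regular graphs, the finite quotients of a tree, are very numerous, and a typical one, though by no means every one, mixes as fast as its degree permits. We show that both features change for finite quotients of buildings of type $\At_d$, $d\geq 2$. On \emph{every} such $(q+1)$-regular complex with $n$ chambers, the geodesic flow from a typical chamber mixes at time $\log_q n+O(1)$. Neither the Ramanujan property, nor arithmeticity, nor a large injectivity radius is assumed, and exotic buildings are included. We deduce that the number of colorable $2$-complexes with $n$ triangles whose links are projective planes of order $q$ is at most $\exp\big(n(\log n)^{1/2+o(1)}\big)$. Hence these complexes have no random model with entropy of order $n\log n$, as regular graphs do. The proofs rest on an entropy inequality in affine planes.
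\end{abstract}

\section{Introduction}

Much of what is known about $k$-regular graphs comes from choosing them at random, and two facts explain why. First, there are many to choose from: for $k\geq 3$ and $k\mid n$, the number of bipartite $k$-regular graphs with $n$ edges is $n^{(1-2/k+o(1))n}$. Second, a random graph is much better than an arbitrary one. For example, the non-backtracking walk on a random $k$-regular graph mixes at time $\log_{k-1}n+O(1)$, see \cite{LS10}. This is optimal up to the additive constant, whereas an arbitrary regular graph may have diameter of order $n$.

Lubotzky, Luria and Rosenthal \cite{LLR18} describe colorable $k$-regular $d$-complexes as quotients of one arboreal complex $T_{d,k}$, and propose a random model based on this description. Among the quotients of $T_{d,q+1}$ they single out the Bruhat--Tits buildings of type $\At_d$, whose finite quotients include the Ramanujan complexes of \cite{LSV05}. Their model exerts no control on the links. Finding random complexes of bounded degree which share the good properties of these examples is a central theme of the subject, see \cite{Lub18}.

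The goal of this paper is to show that, for complexes with the local structure of such a building, the two facts above are reversed. Randomness is not needed for optimal mixing, since every such complex mixes optimally. Partly as a consequence, little randomness is available, since there are few such complexes.

To state the results we need two definitions. We call the $d$-cells of a $d$-complex \emph{chambers}, and we allow multicomplexes in the sense of \cite{LLR18}. In the \emph{line graph}, two chambers are neighbors if they share a $(d-1)$-cell.

\begin{definition}[$\At_d$-complex]\label{def:complex}
Let $d,q\geq2$. An \emph{$\At_d$-complex of order $q$} is a finite pure $d$-complex with connected line graph, whose vertices are properly colored by $\BZ/(d+1)$, with the following property. The link of a $(d-2)$-cell missing the colors $i$ and $j$ is the incidence graph of a projective plane of order $q$ if $j=i\pm1$, and is $K_{q+1,q+1}$ otherwise.
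\end{definition}

For $d=2$ this says that all vertex links are projective planes. The planes need not be Desarguesian, or isomorphic to one another. There are examples which do not come from local fields \cite{CMSZ93}. They are called exotic, and their fundamental groups are not linear \cite{BCL19}.

An \emph{$i$-panel} is the set of $q+1$ chambers containing a given $(d-1)$-cell which misses the color $i$. The following analogue of the non-backtracking walk was introduced in \cite{LLP20}.

\begin{definition}[Geodesic flow]
The \emph{geodesic flow} is the random sequence of chambers $c_0,c_1,\ldots$ in which $c_0$ is uniform, and $c_t$ is uniform among the $q$ other chambers in the $t$-panel of $c_{t-1}$, colors being read modulo $d+1$. We denote by $\mu_t^c$ the law of $c_t$ given $c_0=c$, and by $\mathfrak u$ the uniform law on the chambers.
\end{definition}

If there are $n$ chambers, the flow cannot mix before time $\log_qn$, since $\mu^c_t$ is supported on at most $q^t$ of them. Our first theorem says that this is the only obstruction. Here $H$ denotes Shannon entropy.

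\begin{theorem}[Cutoff with a bounded window]\label{thm:mixing}
There is a constant $C=C(d,q)$ with the following property. Let $X$ be an $\At_d$-complex of order $q$ with $n$ chambers, and let $L=\lfloor\log_qn\rfloor$. Then
\begin{equation}\label{eq:entropy}
H(c_t\,|\,c_0)\geq\min\{t\log q,\ \log n\}-C\qquad\text{for all }t\geq0,
\end{equation}
and
\begin{equation}\label{eq:tv}
\frac1n\sum_c\|\mu^c_{L+s}-\mathfrak u\|_{\TV}\leq\frac Cs\qquad\text{for all }s\geq1.
\end{equation}
On the other hand, $\|\mu^c_{L-s}-\mathfrak u\|_{\TV}\geq1-q^{-s}$ for every $c$ and $0\leq s\leq L$.
\end{theorem}

In particular, all but a fraction $C/s$ of the pairs of chambers are at distance at most $\log_qn+s$ in the line graph. If the color-preserving automorphisms have boundedly many orbits on chambers, then the flow mixes in this time from every starting point.

Cutoff at time $\log_qn$ was proved for Ramanujan complexes by Lubetzky, Lubotzky and Parzanchevski \cite{LLP20}, with a window of order $\log\log n$, following \cite{LP16} for graphs. Nestoridi and Sarnak \cite{NS23} obtained a bounded window for Ramanujan graphs of logarithmic girth. In number theory the corresponding property is Sarnak's optimal lifting \cite{Sar15}, which is usually derived from density theorems for automorphic spectra \cite{GK23,AsB24}. Theorem \ref{thm:mixing} uses no spectral information beyond the existence of a gap.

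Our second theorem concerns $d=2$, the case in which the buildings are not classified.

\begin{theorem}[Counting]\label{thm:counting}
There is a constant $C=C(q)$ such that, for $n\geq16$, the number of isomorphism types of $\At_2$-complexes of order $q$ with $n$ chambers is at most
\[
\exp\big(Cn\sqrt{\log n}\,(\log\log n)^4\big).
\]
\end{theorem}

The bound is $n^{o(n)}$, and it counts the quotients of all $\At_2$-buildings of order $q$ together. We expect an exponential bound, and have not been able to prove it. We also prove nothing about the number of high dimensional expanders with other links. Section \ref{sec:applications} returns to both points.

Let us describe the proofs. Entropy is lost when the past of a trajectory cannot be recovered from its endpoints. Given the endpoints, the last two steps form a random point in an affine plane, and the last step is its projection in some direction. A trajectory can be moved sideways, which shows that this direction is essentially random. A random projection carries more than half of the entropy of a point, unless the point is deterministic or uniform. But consecutive steps lose almost equal amounts of entropy. Hence, apart from a summable error, one of these two extremes holds. The spectral gap then excludes the uniform one before time $L$.

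This dichotomy is a finite relative of Marstrand's projection theorem \cite{Mar54} and of the high entropy method of Einsiedler and Katok \cite{EK03}. For another effective form of higher rank rigidity, in Lie groups, see \cite{GMSY26}.

For Theorem \ref{thm:counting} we cut the complex into cells of radius about $\sqrt{\log n}$, in such a way that few pairs of cells meet. The idea that Voronoi cells in higher rank meet along long walls is due to Fr\k{a}czyk, Mellick and Wilkens \cite{FMW23}, see also \cite{Slu26}. They work with free actions. Here Theorem \ref{thm:mixing} replaces freeness.

Section \ref{sec:prelim} contains notation and the spectral gap, and Section \ref{sec:planes} the inequality in affine planes. The two theorems are proved in Sections \ref{sec:flow} and \ref{sec:counting}. In Section \ref{sec:applications} we apply them to lattices and to the random model of \cite{LLR18}.

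\section{Preliminaries}\label{sec:prelim}

Throughout, $X$ is an $\At_d$-complex of order $q$, its set of chambers is $\CC$, and $n=|\CC|$, $L=\lfloor\log_qn\rfloor$. The letter $C$ denotes constants which depend only on $d$ and $q$, and may change from line to line. Logarithms are natural unless a base is shown. We use the chain rule for entropy, the fact that conditioning reduces entropy, and Pinsker's inequality. Mutual information is denoted by $I(\cdot\,;\cdot)$.

The chambers containing a $(d-2)$-cell which misses the colors $i,j$ form an \emph{$\{i,j\}$-residue}. If $j=i\pm1$, they are the flags of a projective plane, whose points and lines are the panels of the two colors. Otherwise they form a $(q+1)\times(q+1)$ grid, whose rows and columns are the panels.

Norms, means and variances of functions on $\CC$ are taken with respect to $\mathfrak u$. Let $E_i$ be the operator which averages over $i$-panels, and let $Q_i=1-E_i$. Let $T_iw(c)$ be the average of $w$ over the $q$ other chambers in the $i$-panel of $c$.

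The next lemma is a case of the angle criterion of \cite{DJ02,Kas11}. We include the short proof.

\begin{lemma}[Spectral gap]\label{lem:gap}
Let $\gamma=\sqrt q/(q+1)<1/2$. Then $\sum_i\|Q_iw\|^2\geq(1-2\gamma)\Var(w)$ for every $w:\CC\to\mathbb R$.
\end{lemma}

\begin{proof}
The nontrivial singular values of the incidence matrix of a projective plane equal $\sqrt q$. Hence for $j=i\pm1$ the nonzero eigenvalues of $Q_i+Q_j$ are $1\pm\gamma$ and $2$. It follows that
\[
Q_iQ_j+Q_jQ_i=(Q_i+Q_j)^2-(Q_i+Q_j)\geq-\gamma(Q_i+Q_j).
\]
For the other pairs, $Q_i$ and $Q_j$ commute, so $Q_iQ_j\geq0$. Each color has two neighbors, and therefore $Q=\sum_iQ_i$ satisfies $Q^2\geq(1-2\gamma)Q$. The kernel of $Q$ consists of the constants, since the line graph is connected.
\end{proof}

For a color $i$ and functions $w,w'$, put
\[
\CE_i(w,w')=\frac1{nq}\sum_{(c,c')}\big(w'(c')-w(c)\big)^2,
\]
where the sum is over ordered pairs of distinct chambers in a common $i$-panel.

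\begin{lemma}[Poincar\'e inequality along a word]\label{lem:poincare}
Let $i_1,\ldots,i_k$ be a sequence in which every color occurs. There are $C_0$ and $\rho<1$, depending only on $d,q,k$, such that:
\begin{enumerate}
\item[(1)] $\Var(w_0)\leq C_0\sum_{j=1}^k\CE_{i_j}(w_{j-1},w_j)$ for all functions $w_0,\ldots,w_k$.
\item[(2)] $T_{i_k}\cdots T_{i_1}$ has norm at most $\rho$ on functions of mean zero.
\end{enumerate}
\end{lemma}

\begin{proof}
As $q\geq2$, the graph $K_{q+1,q+1}$ minus a perfect matching is connected. So the contribution of one panel to $\CE_i(w,w')$ vanishes only if $w$ and $w'$ equal the same constant there. Comparing quadratic forms on one panel gives
\[
\|Q_iw\|^2+\|w'-w\|^2\leq C\,\CE_i(w,w').
\]
By the triangle inequality, every $\|Q_{i_j}w_0\|^2$ is at most a constant times the sum in (1). Now (1) follows from Lemma \ref{lem:gap}.

For (2), take $w_0$ of mean zero and $w_j=T_{i_j}w_{j-1}$. Then $\CE_{i_j}(w_{j-1},w_j)=\|w_{j-1}\|^2-\|w_j\|^2$, and (1) becomes $\|w_0\|^2\leq C_0(\|w_0\|^2-\|w_k\|^2)$.
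\end{proof}

\section{An entropy inequality in affine planes}\label{sec:planes}

Let $m$ be a line in a projective plane of order $q$. The $q^2$ points outside $m$ form an affine plane. For $\theta\in m$ and an affine point $p$, let $\pi_\theta(p)$ be the line through $p$ and $\theta$. For a probability measure $\nu$ on the affine plane define
\[
a(\nu)=\frac1{q+1}\sum_{\theta\in m}H(\pi_\theta\nu),\qquad b(\nu)=H(\nu)-a(\nu),\qquad g(\nu)=a(\nu)-b(\nu).
\]
We say that $\nu$ is \emph{$\eta$-uniform} if $|q^2\nu(p)-1|\leq\eta$ for all $p$.

\begin{lemma}\label{lem:plane}
We have $g(\nu)\geq0$, with equality only if $\nu$ is a point mass or uniform. Moreover, for every $\eta>0$ there is $\kappa=\kappa(q,\eta)>0$ such that $g(\nu)\geq\kappa H(\nu)$ whenever $\nu$ is not $\eta$-uniform.
\end{lemma}

\begin{proof}
Two distinct projections determine the point. Hence $g(\nu)$ is the average of $I(\pi_\theta;\pi_{\theta'})$ over the pairs $\theta\neq\theta'$, and is nonnegative.

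Suppose that $g(\nu)=0$. Then $\nu(p)=\nu(\ell)\nu(\ell')$ for any two distinct lines $\ell,\ell'$ through $p$. There are at least three such lines, so if $\nu(p)=x^2>0$, they all have mass $x$. Summing over them gives $(q+1)x=1+qx^2$, that is, $x=1$ or $x=1/q$. Thus $\nu$ is a point mass or uniform.

Next let $\nu(p)=1-\delta$ with $\delta>0$ small. Then $H(\nu)=\delta\log(1/\delta)+O_q(\delta)$. Let $\delta_\theta\leq\delta$ be the mass outside the line $\pi_\theta(p)$. Then $H(\pi_\theta\nu)\geq\delta_\theta\log(1/\delta)$. Every other point lies on exactly one line through $p$, so the average of $\delta_\theta$ is $\delta q/(q+1)\geq2\delta/3$. Therefore
\[
g(\nu)=2a(\nu)-H(\nu)\geq\tfrac13\delta\log(1/\delta)-O_q(\delta)\geq\tfrac14H(\nu)
\]
in a neighborhood of the point masses. Outside this neighborhood and the set of $\eta$-uniform measures, $g$ has a positive lower bound by compactness, while $H\leq2\log q$. Finally, there are only finitely many planes of order $q$.
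\end{proof}

\section{The entropy of the geodesic flow}\label{sec:flow}

In this section we prove Theorem \ref{thm:mixing}. Every $c_t$ is uniform, and the reversed flow also has $q$ equally likely moves. We may therefore extend the flow to negative times. For $t\geq1$ let
\[
h_t=H(c_{t-1}\,|\,c_t,c_0)\in[0,\log q].
\]
Expanding $H(c_{t-1},c_t\,|\,c_0)$ in two ways and summing, we get
\begin{equation}\label{eq:loss}
H(c_t\,|\,c_0)=t\log q-(h_1+\cdots+h_t).
\end{equation}
So our task is to show that $h_1+\cdots+h_L\leq C$.

\subsection{Moving a trajectory sideways}

The chambers $c_t,c_{t+1},c_{t+2}$ lie in one $\{t+1,t+2\}$-residue. We view it as a projective plane in which the $(t+2)$-panels are the points and the $(t+1)$-panels are the lines. As flags,
\[
c_t=(P_t,\ell),\qquad c_{t+1}=(\theta,\ell),\qquad c_{t+2}=(\theta,M_t).
\]
Here $P_t$ is the $(t+2)$-panel of $c_t$, and $M_t$ is the $(t+1)$-panel of $c_{t+2}$. The point $P_t$ is not on the line $M_t$, and $\ell=\pi_\theta(P_t)$. Thus, once $c_{t+2}$ is known, the pair $(c_t,c_{t+1})$ is equivalent to the affine point $P_t$, and $c_{t+1}$ is equivalent to its projection $\pi_\theta(P_t)$.

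\begin{lemma}\label{lem:side}
Let $r\leq t$ and $r\equiv t \pmod d$. Given $(P_r,P_t,M_t)$, the chamber $c_{t+2}$ is uniform in the panel $M_t$.
\end{lemma}

\begin{proof}
Reveal the panels $P_r,M_r,P_{r+d},M_{r+d},\ldots$ in this order. We show by induction that $c_t$ is uniform in $P_t$ when $P_t$ is revealed, and that $c_{t+2}$ is uniform in $M_t$ when $M_t$ is revealed. This holds for $P_r$, since $c_r$ is uniform.

Suppose that $c_t$ is uniform in $P_t$. Then $(\ell,\theta,M_t)$ is uniform over its $(q+1)q^2$ possible values. These correspond bijectively to the pairs $(m,\theta)$ with $P_t\notin m$ and $\theta\in m$. So, given $M_t$, the point $\theta$ is uniform on it.

The next $d-2$ steps have colors $t+3,\ldots,t+d$. None of them is equal or adjacent to $t+1$ modulo $d+1$. Each of these steps therefore takes place in a grid whose rows are $(t+1)$-panels. It keeps the column, and chooses the new row independently of the column. Hence the chamber stays uniform in its $(t+1)$-panel, given all these panels. At time $t+d$ this panel is $P_{t+d}$, because $t+d+2\equiv t+1\pmod{d+1}$.
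\end{proof}

\subsection{Saturated and unsaturated times}

For $t\geq0$, let $\nu_t$ be the conditional law of $P_t$ given $(c_0,c_{t+2})$. It is a random measure on an affine plane, and by the Markov property
\begin{equation}\label{eq:nu}
\BE H(\nu_t)=h_{t+1}+h_{t+2}.
\end{equation}
Let $C_0$ be the constant of Lemma \ref{lem:poincare} for $k=d+1$. Fix $0<\eta\leq1/10$, depending only on $d$ and $q$, such that $C_0(d+1)\eta^2\leq1/2$. We call the time $t$ \emph{saturated} if $\nu_t$ is $\eta$-uniform, and denote this event by $S_t$. It depends only on $(c_0,c_{t+2})$. Put
\[
u_t=\BE\big[H(\nu_t)\,\mathbf 1_{S_t^c}\big].
\]

\begin{proposition}[Unsaturated times lose bounded entropy]\label{prop:unsat}
$\sum_{t\geq0}u_t\leq C$.
\end{proposition}

\begin{proof}
Let $V=(c_{1-d},\ldots,c_0)$. By the Markov property, we may condition on $V$ instead of $c_0$ in the definitions of $h_t$ and $\nu_t$. Given $t\geq0$, let $r\in\{1-d,\ldots,0\}$ be congruent to $t$ modulo $d$. Then $P_r$ is a function of $V$. Let $\widetilde\nu_t$ be the conditional law of $P_t$ given $(P_r,c_{t+2})$, and let
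\[
\varepsilon_t=I(P_t;V\,|\,P_r,c_{t+2})=\BE H(\widetilde\nu_t)-\BE H(\nu_t).
\]
This is also the expected relative entropy of $\nu_t$ with respect to $\widetilde\nu_t$.

By the Markov property, $\varepsilon_t=H(V|P_r,c_{t+2})-H(V|P_r,c_t)$. For fixed $r$, the quantity $H(V|P_r,c_j)$ is nondecreasing in $j\geq0$ and is at most $H(V|P_r)\leq d\log(q+1)$. As $d\geq2$, the intervals $[t,t+2]$ with $t\equiv r$ have disjoint interiors. Hence
\begin{equation}\label{eq:eps}
\sum_{t\geq0}\varepsilon_t\leq d^2\log(q+1).
\end{equation}

By Lemma \ref{lem:side}, the measure $\widetilde\nu_t$ depends only on $(P_r,M_t)$, and given this pair the direction $\theta$ is uniform. Consequently
\[
\BE\,a(\widetilde\nu_t)=H(c_{t+1}|c_{t+2},P_r)\geq h_{t+2},\qquad
\BE\,b(\widetilde\nu_t)=H(c_t|c_{t+1},c_{t+2},P_r)\geq h_{t+1}.
\]
By \eqref{eq:nu}, the two excesses add up to $\varepsilon_t$. So $\BE\,g(\widetilde\nu_t)\leq h_{t+2}-h_{t+1}+\varepsilon_t$. The differences telescope, and \eqref{eq:eps} gives
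\begin{equation}\label{eq:g}
\sum_{t\geq0}\BE\,g(\widetilde\nu_t)\leq C.
\end{equation}

Let $U_t$ be the event that $\widetilde\nu_t$ is $(\eta/2)$-uniform. It depends only on $(P_r,c_{t+2})$, and $\widetilde\nu_t$ is the conditional mean of $\nu_t$ given this pair. By concavity of entropy and Lemma \ref{lem:plane},
\[
\BE\big[H(\nu_t)\mathbf 1_{U_t^c}\big]\leq\BE\big[H(\widetilde\nu_t)\mathbf 1_{U_t^c}\big]\leq C\,\BE\,g(\widetilde\nu_t).
\]
On $U_t\setminus S_t$ the two measures differ by at least $\eta/(2q^2)$ at some point. Pinsker's inequality and Markov's inequality give $\BP(U_t\setminus S_t)\leq C\varepsilon_t$. Thus $u_t\leq C\,\BE g(\widetilde\nu_t)+C\varepsilon_t$, and we conclude by \eqref{eq:eps} and \eqref{eq:g}.
\end{proof}

It follows that a trajectory rarely passes from one kind of time to the other.

\begin{lemma}\label{lem:switch}
$\sum_{t\geq0}\BP(S_t\triangle S_{t+1})\leq C$.
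\end{lemma}

\begin{proof}
Let $\beta_t$ be the conditional law of $c_{t+1}$ given $(c_0,c_{t+2})$. On the one hand, $\beta_t$ is a projection of $\nu_t$. On the other hand, by the Markov property, it is $\nu_{t+1}$ conditioned on the line which corresponds to $c_{t+2}$. Hence
\[
H(\beta_t)\leq H(\nu_t),\qquad \BE\big[H(\beta_t)\,\big|\,c_0,c_{t+3}\big]\leq H(\nu_{t+1}).
\]
The same two descriptions show that on $S_t\cup S_{t+1}$ all atoms of $\beta_t$ are at most $\frac{1+\eta}{(1-\eta)q}<\frac23$, so that $H(\beta_t)>\frac13$. Therefore $\BP(S_{t+1}\setminus S_t)\leq3u_t$ and $\BP(S_t\setminus S_{t+1})\leq3u_{t+1}$. Apply Proposition \ref{prop:unsat}.
\end{proof}

\subsection{Saturation does not occur early}

\begin{proposition}\label{prop:sat}
$\sum_{t=0}^L\BP(S_t)\leq C$.
\end{proposition}

\begin{proof}
Condition on $c_0$, and let $f_t=n\mu_t^{c_0}$ be the density of $c_t$. Let $F_t$ be the set of possible values of $c_{t+2}$ for which $S_t$ holds. Put
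\[
w_t=\sqrt{f_{t+2}}\;\mathbf 1_{F_t},\qquad m_t=\BP(S_t|c_0)=\|w_t\|^2,\qquad \tau_t=\BP(S_t\triangle S_{t+1}|c_0).
\]
We claim that
\begin{equation}\label{eq:energy}
\CE_{t+3}(w_t,w_{t+1})\leq\eta^2m_t+2\tau_t.
\end{equation}
Let $c\neq c'$ lie in a $(t+3)$-panel. The probability that $(c_{t+2},c_{t+3})=(c,c')$ is $f_{t+2}(c)/(nq)$. If $c'\in F_{t+1}$, then
\[
\frac{f_{t+2}(c)}{f_{t+3}(c')}=q\,\BP(c_{t+2}=c\,|\,c_0,\ c_{t+3}=c')\in[1-\eta,1+\eta],
\]
since the last probability is the mass of a line under an $\eta$-uniform measure. So $(w_{t+1}(c')-w_t(c))^2$ is at most $\eta^2f_{t+2}(c)$ if both $c\in F_t$ and $c'\in F_{t+1}$. It is at most $2f_{t+2}(c)$ if exactly one of these holds, and is zero otherwise. Summing gives \eqref{eq:energy}.

The function $w_t$ is supported on at most $q^{t+2}$ chambers, and $\|w_t\|\leq1$. By Cauchy--Schwarz, the square of its mean is at most $q^{t+2}/n$. Hence $m_t\leq q^{t+2}/n+\Var(w_t)$. We bound the variance by Lemma \ref{lem:poincare}(1), applied to $w_t,\ldots,w_{t+d+1}$, and obtain
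\[
\sum_{t=0}^Lm_t\leq2q^2+C_0(d+1)\sum_{t=0}^{L+d}\big(\eta^2m_t+2\tau_t\big).
\]
By the choice of $\eta$, and since $m_t\leq1$, this gives $\sum_{t\leq L}m_t\leq C+C\sum_t\tau_t$. Average over $c_0$ and use Lemma \ref{lem:switch}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:mixing}}

By \eqref{eq:nu}, we have $h_{t+1}\leq u_t+2\log q\cdot\BP(S_t)$. Propositions \ref{prop:unsat} and \ref{prop:sat}, together with \eqref{eq:loss}, prove \eqref{eq:entropy} for $t\leq L$. The operators $T_i$ are doubly stochastic, so $H(c_t|c_0)$ is nondecreasing. This proves \eqref{eq:entropy} for $t>L$ as well.

For \eqref{eq:tv}, let $f=n\mu_L^c$ and let $\Delta(c)$ be the mean of $f\log f$. By \eqref{eq:entropy}, the average of $\Delta(c)$ over $c$ is at most $C$. For $\Lambda>1$ write $f=f\mathbf 1_{f>\Lambda}+f\mathbf 1_{f\leq\Lambda}$. The first part has mean at most $(\Delta(c)+1)/\log\Lambda$, and the second has norm at most $\sqrt\Lambda$. Applying Lemma \ref{lem:poincare}(2) to the second part, we get
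\[
\|\mu^c_{L+s}-\mathfrak u\|_{\TV}\leq\frac{\Delta(c)+1}{\log\Lambda}+\rho^{\lfloor s/(d+1)\rfloor}\sqrt\Lambda .
\]
Take $\Lambda=\rho^{-s/(d+1)}$ and average over $c$. Finally, the lower bound holds because $\mu^c_{L-s}$ is supported on at most $q^{-s}n$ chambers. \qed

\section{Counting complexes of type $\At_2$}\label{sec:counting}

In this section $d=2$. Any two colors are then adjacent, so Theorem \ref{thm:mixing} holds for every ordering of the colors. We assume that $n$ is large in terms of $q$.

\subsection{Straight maps and paths}

Let $W=\langle s_0,s_1,s_2\rangle$ be the Coxeter group of type $\At_2$, with length function $\ell$. We identify $W$ with the set of triangles in the equilateral tiling of the plane. A \emph{gallery} is a walk in the line graph, and a subset of $W$ is \emph{convex} if it contains every minimal gallery between two of its elements.

By a theorem of Tits \cite{Tit81}, the universal cover $\CB$ of $X$ is a building of type $\At_2$. Let $\delta$ be its $W$-valued distance. A map $\widetilde\varphi$ from a subset of $W$ to the chambers of $\CB$ is an \emph{isometry} if $\delta(\widetilde\varphi(v),\widetilde\varphi(w))=v^{-1}w$ for all $v,w$. Every isometry extends to all of $W$ \cite[Theorem 5.73]{AB08}. The extension is unique on the convex hull, since a minimal gallery is determined by its type and endpoints. For a convex set $\Omega$, we call a map $\varphi:\Omega\to\CC$ \emph{straight} if it lifts to an isometry.

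\begin{lemma}\label{lem:straight}
Let $\varphi$ be a uniformly random straight map on a finite convex set $\Omega'$. Let $v_0,\ldots,v_k$ be a minimal gallery in $\Omega'$ of type $i_1,\ldots,i_k$. Then $\varphi(v_0),\ldots,\varphi(v_k)$ is the Markov chain with uniform start and transition operators $T_{i_1},\ldots,T_{i_k}$.
\end{lemma}

\begin{proof}
Let $\Omega$ be convex, with $w\in\Omega$ and $ws_i\notin\Omega$. Then $\Omega$ lies on one side of the wall between $w$ and $ws_i$. That is, $\ell(v^{-1}ws_i)>\ell(v^{-1}w)$ for all $v\in\Omega$. So an isometry $\widetilde\varphi$ on $\Omega$ remains an isometry if $ws_i$ is sent to any of the $q$ other chambers in the $i$-panel of $\widetilde\varphi(w)$. Hence each straight map on $\Omega$ has exactly $q$ straight extensions to the convex hull of $\Omega\cup\{ws_i\}$, one for each such chamber.

By iterating, we see that $\varphi$ restricts to a uniform straight map on every nonempty convex subset. We also see that the straight maps on the hull of $v_0,\ldots,v_k$ correspond bijectively to the $nq^k$ galleries of the given type in $X$.
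\end{proof}

The elements
\[
t_1=(s_0s_1s_2)^2,\qquad t_2=(s_0s_2s_1)^2
\]
are the translations by three times the two fundamental coweights. They commute. For $\lambda=(a,b)$ with $a,b\geq0$, the element $t^\lambda=t_1^at_2^b$ has length $6|\lambda|$, where $|\lambda|=a+b$.

\begin{definition}[Paths]
A \emph{path of degree $\lambda$} is a straight map $\varphi$ on the convex hull of $\{1,t^\lambda\}$. For $0\leq\mu\leq\lambda$, coordinatewise, we write $\varphi(\mu)$ for $\varphi(t^\mu)$. The path goes from $\varphi(0)$ to $\varphi(\lambda)$. Let $A_\lambda(x,y)$ be the number of paths of degree $\lambda$ from $x$ to $y$.
\end{definition}

Since lengths add, a path of degree $\lambda+\mu$ is the same thing as a path of degree $\lambda$ followed by a path of degree $\mu$. All row and column sums of $A_\lambda$ equal $q^{6|\lambda|}$.

\subsection{Two estimates for random paths}

For a uniform path $\varphi$ of degree $\lambda$, let
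\[
D(\lambda)=H\big(\varphi\,\big|\,\varphi(0),\varphi(\lambda)\big)=6|\lambda|\log q-H\big(\varphi(\lambda)\,\big|\,\varphi(0)\big).
\]

\begin{lemma}[Entropy loss in all directions]\label{lem:directions}
Let $L'=\lfloor L/6\rfloor$. For $0\leq a,b\leq L'$ we have $D(a,b)\leq C(1+ab/L')$.
\end{lemma}

\begin{proof}
Paths of degree $(a,0)$ or $(0,b)$ are trajectories of geodesic flows. So Theorem \ref{thm:mixing} gives $D(L',0)\leq C$ and $D(0,b)\leq C$. By the Markov property, $H(\varphi(L',b)|\varphi(0))\geq H(\varphi(L',b)|\varphi(0,b))$. Hence $D(L',b)\leq C+6b\log q$.

Let $\psi$ be the final segment of degree $(1,0)$ in a uniform path of degree $(a+1,b)$. The chain rule gives
\[
D(a+1,b)-D(a,b)=H\big(\psi\,\big|\,\varphi(0),\varphi(a+1,b)\big).
\]
For $a\geq1$, conditioning also on $\varphi(1,0)$ turns the right hand side into $D(a,b)-D(a-1,b)$. Thus $D$ is convex in $a$, and $D(a,b)\leq D(0,b)+(a/L')D(L',b)$.
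\end{proof}

From now on let $R=\lfloor\sqrt L\rfloor$. For a path $\varphi$ of degree $\lambda$, consider the chambers $\varphi(a,R-a)$ with $0\leq(a,R-a)\leq\lambda$. Let $Z(\varphi)\leq R+1$ be the largest number of times that one chamber occurs among them.

\begin{lemma}[Few repetitions]\label{lem:line}
For a uniform path of any fixed degree, $\BP(Z>C\log R)\leq R^{-2}$.
\end{lemma}

\begin{proof}
The translation $v=t_1t_2^{-1}$ satisfies $\ell(v^j)=j\ell(v)$ for $j\geq0$. So the elements $t^{(a,R-a)}$ lie in order on a minimal gallery. By Lemma \ref{lem:straight}, their images form a Markov chain, whose transition operator is the product of the $T_i$ along a reduced word for $v$. This word contains all three colors, since $v$ has infinite order.

By Lemma \ref{lem:poincare}(2), the probability of being at the starting chamber after $j$ steps is at most $1/n+\rho^j$. Fix $j_0$ with $\sum_{j\geq1}\rho^{jj_0}\leq1/4$, and recall that $R\leq n/4$. From any start, the chain observed every $j_0$ steps returns within time $R$ with probability at most $1/2$. If $Z>kj_0$, this observed chain returns $k$ times from one of at most $R+1$ starting times. This has probability at most $(R+1)2^{-k}$. Take $k=\lceil4\log_2R\rceil$.
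\end{proof}

\subsection{Two partitions with few contacts}

Write $x\to y$ if $A_e(x,y)>0$ for some $e\in\{(0,0),(1,0),(0,1)\}$. In particular, $x\to x$.

\begin{proposition}\label{prop:cells}
There are maps $f^-,f^+:\CC\to\CC$, moving each chamber by at most $6R$ in the line graph, such that the set
\[
\CP=\big\{(f^-(x),f^+(y))~:~x\to y\big\}
\]
has at most $Cn(\log R)^4/R$ elements.
\end{proposition}

\begin{proof}
Let $K=\sum_{a=0}^RA_{(a,R-a)}$. Its row and column sums equal $\sigma=(R+1)q^{6R}$. We use the standard device of exponential clocks. Let $\xi^-_o$ and $\xi^+_z$, for $o,z\in\CC$, be independent exponential variables of mean one. Let $f^-(x)$ be the chamber $o$ which minimizes $\xi^-_o/K(o,x)$, and let $f^+(y)$ be the chamber $z$ which minimizes $\xi_z^+/K(y,z)$. We bound $\BE|\CP|$.

Each minimum is exponential with rate $\sigma$. It exceeds $\tau=(\log R)/\sigma$ with probability $1/R$. So the pairs $x\to y$ for which either minimum exceeds $\tau$ contribute at most $Cn/R$.

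Now fix $e$, and consider the remaining pairs with $A_e(x,y)>0$. They can produce $(o,z)$ only if $\tau^{-1}(\xi_o^-,\xi_z^+)$ lies in the union of rectangles
\begin{equation}\label{eq:rect}
\bigcup_{A_e(x,y)>0}[0,K(o,x)]\times[0,K(y,z)].
\end{equation}
This has probability at most $\tau^2$ times the area of \eqref{eq:rect}. Group the rectangles of positive area according to $j=\lfloor\log_2K(o,x)\rfloor$. In each nonempty group choose a tallest one, indexed by $(x_j,y_j)$. The area of \eqref{eq:rect} is then at most $2\sum_jK(o,x_j)K(y_j,z)$. Let $G(o,z)$ be the set of the chambers $x_j$, which are distinct. The expected contribution of $e$ is at most
\begin{equation}\label{eq:sum}
2\tau^2\sum_{o,z}\ \sum_{x\in G(o,z)}K(o,x)\,(A_eK)(x,z).
\end{equation}

Let $N=2R+|e|$, and let $\Phi$ be the set of all paths whose degree $\lambda$ satisfies $|\lambda|=N$. Then
\[
|\Phi|=(N+1)nq^{6N}\leq Cn\sigma^2/R.
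\]
For $\varphi\in\Phi$ going from $o$ to $z$, write $G(\varphi)=G(o,z)$. The double sum in \eqref{eq:sum} counts certain triples of consecutive paths, the first of which has some degree $(a,R-a)$. Concatenation maps these triples injectively to pairs $(\varphi,a)$ with $\varphi\in\Phi$ and $\varphi(a,R-a)\in G(\varphi)$. For each $\varphi$ there are at most $|G(\varphi)|Z(\varphi)$ such values of $a$. So \eqref{eq:sum} is at most
\begin{equation}\label{eq:last}
\frac{Cn(\log R)^2}{R}\ \BE\big[|G(\varphi)|Z(\varphi)\big],
\end{equation}
where $\varphi$ is uniform in $\Phi$.

Let $K'(o,z)$ be the number of paths in $\Phi$ from $o$ to $z$. Appending one fixed path from $x_j$ to $z$ shows that $K(o,x_j)\leq K'(o,z)$. Hence $|G(o,z)|\leq1+\log_2K'(o,z)\leq CR$. Given its endpoints $(o,z)$, the path $\varphi$ is uniform among $K'(o,z)$ possibilities. By Lemma \ref{lem:directions} and $R^2\leq L$,
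\[
\BE\log K'(o,z)=H(\varphi\,|\,o,z)\leq\log(N+1)+\max_{|\lambda|=N}D(\lambda)\leq C\log R.
\]
Thus $\BE|G(\varphi)|\leq C\log R$. Since $|G|Z\leq CR^2$ always, Lemma \ref{lem:line} gives $\BE[|G|Z]\leq C(\log R)^2$. Substitute this in \eqref{eq:last} and sum over the three values of $e$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:counting}}

The links of $X$ are connected, so its edges and vertices can be recovered as the panels and the residues. It therefore suffices to describe the line graph together with the colors of its edges.

Take $f^\pm$ and $\CP$ from Proposition \ref{prop:cells}. Regard $\CP$ as a bipartite graph between the fibers of $f^-$ and the fibers of $f^+$. The two chambers of a pair in $\CP$ are at distance at most $12R+6$. So the degrees of this graph, as well as the sizes of the fibers, are at most $e^{CR}$.

If $x\to y$, then $f^+(x)$ and $f^+(y)$ are both joined to $f^-(x)$. Now let $x,x'$ be distinct chambers of one panel. The panel contains a third chamber. The reduced word for $t_1$ begins with $s_0$, and those for $t_1$ and $t_2$ end with $s_2$ and $s_1$ respectively. By passing through the third chamber, we find $y$ with $x\to y$ and $x'\to y$ if the panel has color $0$, and with $y\to x$ and $y\to x'$ otherwise. In either case $f^+(x)$ and $f^+(x')$ are at distance at most $4$ in the graph $\CP$.

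Number the chambers by $1,\ldots,n$ so that the fibers of $f^+$ are intervals, and number the fibers of $f^-$ arbitrarily. There are at most $2^n$ possibilities for the intervals, and at most $(n^2+1)^{Cn(\log R)^4/R}$ for the graph $\CP$. Given these, there are at most $e^{CR}$ candidates for each of the $3q$ neighbors of each chamber. Hence the number of complexes is at most
\[
\exp\Big(CnR+Cn\frac{(\log R)^4\log n}{R}\Big).
\]
Since $R$ is of order $\sqrt{\log n}$, the theorem follows. \qed

\section{Lattices and random complexes}\label{sec:applications}

\subsection{Finite actions of lattices}

Let $\CB$ be a building of type $\At_d$, $d\geq2$, whose panels have $q+1$ chambers. Let $\Gamma$ act on $\CB$ cocompactly, preserving colors, and freely on vertices. If $\Gamma\backslash\CB$ has $n_0$ chambers, then a subgroup $\Gamma'$ of index $m$ gives an $\At_d$-complex $\Gamma'\backslash\CB$ with $mn_0$ chambers.

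A subset of $\Gamma$ which connects most pairs of points in an action on $m$ points must have size at least of order $m$. Optimal lifting, as usually stated, allows a factor $m^\varepsilon$ more. Theorem \ref{thm:mixing} allows a constant.

\begin{corollary}\label{cor:lifting}
Fix a chamber $c$ of $\CB$ and $\varepsilon>0$. There is a constant $B$, and for each $m$ a set $\Sigma_m\subseteq\Gamma$ of at most $Bm$ elements, each moving $c$ by at most $\log_qm+B$, with the following property. In every transitive action of $\Gamma$ on $m$ points, all but $\varepsilon m^2$ pairs $(y,y')$ satisfy $y'\in y\Sigma_m$.
\end{corollary}

\begin{proof}
Let $t=\lfloor\log_q(mn_0)\rfloor+s$. Let $\Sigma_m$ consist of the elements $g$ for which $c$ is joined to $gc$ by a trajectory of the geodesic flow of length $t$. Then $|\Sigma_m|\leq q^t$. If $\Gamma'$ is a point stabilizer, the points of the action are the chambers of $\Gamma'\backslash\CB$ above $\Gamma c$. Two of them are joined by such a trajectory exactly when $y'\in y\Sigma_m$. By \eqref{eq:tv}, at most $Cn_0^2m^2/s$ pairs of chambers are not joined. Take $s=\lceil Cn_0^2/\varepsilon\rceil$.
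\end{proof}

\begin{corollary}
If $d=2$, then $\Gamma$ has at most $\exp\big(m(\log m)^{1/2+o(1)}\big)$ subgroups of index $m$.
\end{corollary}

\begin{proof}
A subgroup $\Gamma'$ is determined by the complex $\Gamma'\backslash\CB$, its map to $\Gamma\backslash\CB$, and a base chamber. Given the complex, the last two have $e^{O(m)}$ possibilities. Apply Theorem \ref{thm:counting}.
\end{proof}

\subsection{Random complexes}

For $d=2$ and $k=q+1$, the model of \cite{LLR18} chooses three independent permutations of $n$ points, each uniform among those of order dividing $k$. Their cycles are the panels. There are $(n!)^{3(1-1/k)+o(1)}$ outcomes. A given $\At_2$-complex with $n$ chambers arises from $n!\,e^{O(n)}$ of them. Hence, along those $n$ for which such a complex exists, Theorem \ref{thm:counting} gives
\[
\BP(\text{the random multicomplex is an $\At_2$-complex})=n^{-(2-3/k+o(1))n}.
\]
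On this scale, obtaining some $\At_2$-complex is no more likely than obtaining one prescribed complex. More generally, every probability distribution on the isomorphism types of $\At_2$-complexes of order $q$ has entropy $o(n\log n)$.

\begin{remark}
Three questions remain. The first is whether Theorem \ref{thm:mixing} holds from every starting chamber. The second is whether Theorem \ref{thm:counting} can be improved to $C^n$. A natural step would be to show that $D(a,b)$ is bounded for all $a,b$ up to a small multiple of $\log n$. The third is whether a bound $n^{o(n)}$ holds for all bounded degree complexes with vanishing first homology. This is closely tied to Gromov's problem on the number of triangulated homology spheres \cite{ALSY25}. Our argument uses flats, and does not reach that generality.
\end{remark}

\end{document}
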